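# Regularisation by time-independent noise for the generalised parabolic Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove path-by-path well-posedness, up to a possible explosion time, for the singular system $\partial_tu=\Delta u+b(u)+\sigma(u)\xi$ on $\mathbb T^d$, $d\ge2$. Here $\xi$ is a purely spatial Gaussian noise of regularity just below $\gamma-2$, the coefficient $\sigma$ is smooth and nondegenerate, and $b\in\mathcal C^\alpha$ with $\alpha>1-1/\gamma$. The result covers the whole range $\max(0,1-d/4)<\gamma\le1$, and one null set serves all initial conditions. For white noise it allows every Hölder drift when $d=2$, and distributional drifts of any regularity $\alpha>-1$ when $d=3$.

## 1 Introduction

Let $d\ge2$, and let $\xi$ be a time-independent Gaussian noise on $\mathbb T^d$ of regularity just below $\gamma-2$, where
$$\max(0,1-d/4)<\gamma\le1.\tag{1.1}$$
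We study the $\mathbb R^m$-valued system
$$\partial_tu=\Delta u+b(u)+\sigma(u)\xi\tag{1.2}$$
with a *distributional* drift $b$. For smooth $b$ this is the generalised parabolic Anderson model [Hai14, GIP15], the basic PDE counterpart of a rough differential equation. The product $\sigma(u)\xi$ has to be renormalised. Below the range (1.1), either subcriticality fails or the variance of the second order term diverges.

For differential equations, noise restores well-posedness for very irregular drifts. Davie [Dav07] showed that it does so path by path. For additive fractional Brownian noise of Hurst index $H$, Catellier and Gubinelli [CG16] obtained the condition $b\in\mathcal C^\alpha$, $\alpha>1-1/(2H)$. Multiplicative noise was treated in [DG24, CD22]. Dareiotis, Gerencsér, Lê and Ling [DGLL24] then proved strong well-posedness under the Catellier–Gubinelli condition for rough equations with $H\in(1/3,1/2)$. Their work is our starting point. It shows that a noise can regularise the drift even when it must be enhanced for the equation to make sense, and we ask whether this remains true for singular SPDEs.

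There is a parallel theory for the heat equation with space-time white noise [GP93, BM19, ABLM24], extended to multiplicative noise and distributional drift in [DHL24]. All these results rely on the arrival of new randomness in time, usually through Girsanov's theorem or stochastic sewing [Lê20]. In (1.2) there is no such filtration: the solution depends on all of $\xi$ at every positive time. Catellier and Harang [CHa21] treat spatial noise and irregular coefficients, but they add a time-dependent path to produce the regularisation, and they work in a regime without renormalisation. We know of no earlier result in which the spatial noise itself makes (1.2) well posed with a distributional drift, even for constant $\sigma$.

We show that it does so whenever $\sigma$ is nondegenerate and $\alpha>1-1/\gamma$; see Theorem 1.5. For $d=2$ and $\gamma=2H$ our conditions read $H\in(1/4,1/2]$ and $\alpha>1-1/(2H)$. Uniqueness holds for almost every fixed realisation of the noise, simultaneously for all initial conditions.

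*Remark 1.1.* We do not claim that the exponent is optimal. For $d\ge3$ our averaging estimate has room to spare. We also do not address global existence or irregular $\sigma$.

### 1.1 Overview of the strategy

*Removing the singular product.* We solve a driftless stationary equation, obtaining a family $\Phi(x,y)$ indexed by $y\in\mathbb R^m$, and write $u=\Phi(x,v)$. This is an elliptic version of the flow transformation used in [CD22], and a nonlinear relative of the transformation in [HL15]. We then multiply the equation by a solution of the adjoint problem, in the spirit of Rivière's conservation laws [Riv07]. The result is a divergence form system with Hölder coefficients. Uniqueness for it follows if the derivative of the drift along the solution lies in $\mathcal C^{\varepsilon-1}$. This replaces the joint rough path of [DGLL24].

*Averaging in space.* Let $b_n$ be the part of $b$ at frequency $\lambda=2^n$. One expects $\nabla b_n(u)$ to decorrelate at distance $r=\lambda^{-1/\gamma}$. Its average over a cube of size $\ell$ should then gain a factor $(r/\ell)^{d/2}\le r/\ell$. This gives the size $\lambda^{1-\alpha-1/\gamma}$ in $\mathcal C^{-1}$ and explains the condition on $\alpha$. We prove the decorrelation by Gaussian integration by parts along a bump of width about $r$. As in [DGLL24], a smooth cutoff confines the computation to a good event.

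*Induction on frequency.* Integration by parts needs derivatives of the solution with respect to the noise, and these are controlled only by the estimate being proved. We therefore evaluate $b_n$ along the solution with drift $b_{\le n'}$, where $n'$ is slightly smaller than $n$. By induction, that solution is already accurate to within $1/\lambda$. A similar lag is used for dispersive equations with random data [Bri21].

*All initial conditions.* The initial conditions form an infinite-dimensional set. On a small interior cube, however, every solution is very close to one of only $\lambda^{O(1)}$ reference solutions with deterministic labels. This follows from a local version of the covering argument for exponential attractors [EMZ00]. A union bound then gives the estimate for all solutions at once.

### 1.2 Setup and notation

*Function spaces.* We write $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$. The space $\mathcal C^\infty$ consists of the bounded functions with bounded derivatives of all orders, and $\mathcal C^{\alpha+}$ is its closure in $\mathcal C^\alpha$. For $f$ on $\mathbb R^m$, $f=\sum_{n\ge0}f_n$ is the Littlewood–Paley decomposition, with partial sums $f_{\le n}$ and $f_{\le-1}=0$.

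Space-time Hölder seminorms $[\,\cdot\,]_\varepsilon$ refer to the parabolic distance. The seminorm $[w]_{1+\varepsilon}$ is the sum of $[\nabla w]_\varepsilon$ and the $\frac{1+\varepsilon}2$-Hölder seminorm in time. Functions on $\mathbb T^d$ are viewed as periodic functions. Repeated spatial indices are summed, $\mathbb I$ is the identity matrix, and $\mathcal H=\partial_t-\Delta$.

*Probabilistic setup.* The noise has $m_0$ independent centred Gaussian components, each with covariance operator $(1-\Delta)^{2-\gamma-d/2}$. White noise corresponds to $\gamma=2-d/2$. Let $\xi_\delta=\varrho_\delta*\xi$, where $\varrho$ is an even smooth mollifier supported in the unit ball. For $f,C_\delta\in\mathcal C^\infty$, the equation
$$\partial_tu=\Delta u+f(u)+\sigma(u)\xi_\delta-C_\delta(u)\tag{1.3}$$
has a global classical solution.

*The change of variables.* Write $\xi=\zeta+g$ with $g$ a trigonometric polynomial, and put $G(x,u)=\sigma(u)\zeta_\delta(x)-C_\delta(u)$. Suppose that $\Phi(x,y)\in\mathbb R^m$ and $\Theta(x,y)\in\mathbb R^{m\times m}$ solve, for each $y$,
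$$(1-\Delta)(\Phi-y)=G(x,\Phi),\qquad(1-\Delta)(\Theta-\mathbb I)=\Theta\,\partial_uG(x,\Phi).\tag{1.4}$$
Set $\Psi=\partial_y\Phi$, $P=\Theta\Psi$ and $J_i=\Theta\,\partial_i\Psi-\partial_i\Theta\,\Psi$. We call $(\Phi,\Theta,J)$ the *gauge*.

By (1.4), $\partial_iJ_i=\Psi-\Theta$. With $W=(1-\Delta)^{-1}J$ we therefore have $J_i=\partial_js_{ji}+e_i$, where
$$s_{ji}=\partial_iW_j-\partial_jW_i,\qquad e_i=W_i-\partial_i(1-\Delta)^{-1}(\Psi-\Theta).$$
Define
$$a_{ji}=P\,\mathbf 1_{i=j}+s_{ji},\qquad q(x,y,p)=e_ip_i+\Theta\,\partial_y^2\Phi(p_i,p_i)-(\partial_ya_{ji}\,p_j)p_i.$$
Put $u=\Phi(x,v)$ in (1.3) and multiply by $\Theta(x,v)$. Since $2\Theta\,\partial_i\Psi=\partial_iP+J_i$, the chain rule gives
$$\mathcal E(v)=F[f](\cdot,v),\qquad F[f]:=\Theta f(\Phi),\tag{1.5}$$
where, with all coefficients evaluated at $(x,v)$,
$$\mathcal E(v)=P\partial_tv-\partial_j(a_{ji}\partial_iv)-q(x,v,\nabla v)-\Theta\big(\Phi-v+\sigma(\Phi)g_\delta\big).$$

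In Section 3 we choose $C_\delta$ and the decomposition of $\xi$ so that the gauge converges as $\delta\to0$. The limiting coefficients are Hölder in $x$ and smooth in $y$, the matrix $\Theta$ is invertible, and $\Phi(x,\cdot)$ is a diffeomorphism. Then $\mathcal E(v)$ is a well-defined distribution whenever $v$ is locally $\mathcal C^{1+\varepsilon}$, with $P\partial_tv$ given by Young integration in time.

### 1.3 Formulation

**Assumption 1.2.** $b\in\mathcal C^{\alpha+}(\mathbb R^m;\mathbb R^m)$ for some $\alpha\in(1-1/\gamma,1)$.

**Assumption 1.3.** $\sigma\in\mathcal C^\infty(\mathbb R^m;\mathbb R^{m\times m_0})$, and $\sigma\sigma^*$ is uniformly positive definite.

Using $\mathcal C^{\alpha+}$ is no restriction, since $\alpha$ can be lowered slightly. Fix
$$0<\varepsilon<\min\Big(\frac\gamma4,\frac{1-\gamma(1-\alpha)}3\Big).$$
The next definition concerns a fixed realisation of the noise and uses the limiting gauge.

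**Definition 1.4.** A function $u=\Phi(\cdot,v)$ is a *solution* of (1.2) on $[0,T]$ if

1. $v\in\mathcal C^\varepsilon([0,T]\times\mathbb T^d)$ and $\sup_{0<t<T}t^{1/2}\|v\|_{\mathcal C^{1+\varepsilon}([t,T]\times\mathbb T^d)}<\infty$;
2. $F[b_{\le n}](\cdot,v)\to\mathcal E(v)$ in distributions on $(0,T)\times\mathbb T^d$.

**Theorem 1.5.** *Let (1.1) and Assumptions 1.2 and 1.3 hold. There are deterministic counterterms $C_\delta\in\mathcal C^\infty$, depending only on $d,\gamma,\varrho,\sigma$, for which the following hold.*

*(i) Almost surely, for every $u_0\in\mathcal C^{\varepsilon+}(\mathbb T^d;\mathbb R^m)$ there is a solution $u$ on a maximal interval $[0,T_*)$, $T_*>0$. Every solution starting from $u_0$ is a restriction of $u$. If $T_*<\infty$, then $\|u(t)\|_{\mathcal C^\varepsilon}\to\infty$ as $t\uparrow T_*$. For $T<T_*$, the solution map into $\mathcal C^\varepsilon([0,T]\times\mathbb T^d)$ is Lipschitz near $u_0$.*

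*(ii) Let $b^k\in\mathcal C^\infty$ converge to $b$ in $\mathcal C^\alpha$. Let $u_0$ be any $\mathcal C^{\varepsilon+}$-valued random variable, possibly depending on $\xi$. Let $u^{k,\delta}$ solve (1.3) with $f=b^k$ and initial condition $u_0$. Then, for all $T,\vartheta>0$,*
$$\lim_{k\to\infty}\limsup_{\delta\to0}\mathbb P\Big(T<T_*,\ \sup_{[0,T]\times\mathbb T^d}|u^{k,\delta}-u|>\vartheta\Big)=0.$$

The counterterm has the usual form, a linear combination of elementary differentials of $\sigma$. For $\gamma>1/2$ it is $c_\delta\sum_i(\nabla\sigma_i)\sigma_i$, where $\sigma_i$ are the columns of $\sigma$. Part (ii) identifies $u$ without reference to the gauge.

## 2 Preliminaries

Choose $\nu\in(0,1/2]$ with $2\nu\le\alpha-1+(1-3\varepsilon)/\gamma$, and set
$$\kappa=\min(\nu/2,\varepsilon/3),\quad\mu=\kappa\varepsilon/8,\quad\eta=\gamma\mu,\quad j_0=\lceil2(|\alpha|+2)/\kappa\rceil.\tag{2.1}$$
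Implicit constants may depend on these parameters, the coefficients, and the orders of derivatives and moments. They never depend on $\delta$, on a frequency level, or on a length scale.

### 2.1 Sewing on cubes

A *cube* of size $\ell=\ell_Q\le1$ is a set $Q=[t,t+\ell^2]\times(x+[0,\ell]^d)$. It is *dyadic* if $\ell$ is a power of $2$, $t\in\ell^2\mathbb Z$ and $x\in\ell\mathbb Z^d$. Write $\operatorname{av}_Q$ for the average over $Q$, and set
$$\langle w\rangle_Q=\ell\sup_Q|\nabla w|+\ell^{1+\varepsilon}[w]_{1+\varepsilon;Q},\qquad\|w\|_Q=\sup_Q|w|+\langle w\rangle_Q,$$
$$|f|_Q=\ell^{1+\varepsilon}\sup_{Q'\subset Q}\ell_{Q'}^{1-\varepsilon}|\operatorname{av}_{Q'}f|.$$
These are rescaled norms of $\mathcal C^{1+\varepsilon}(Q)$ and $\mathcal C^{\varepsilon-1}(Q)$. Recall that distributions of regularity above $-1$ can be integrated over cubes.

Every cube is a union of non-overlapping dyadic cubes in which those of size $\ell'$ fill a fraction $O(\ell'/\ell)$. Suprema such as the last one may therefore be restricted to dyadic cubes, at the cost of a constant.

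The definition, the divergence theorem and Young's estimate in time give, respectively,
$$|f|_Q\le\ell^2\sup_Q|f|,\qquad|\partial_jf|_Q\lesssim\ell^{1+\varepsilon}[f]_{\varepsilon;Q},\qquad|f\partial_tw|_Q\lesssim\Big(\sup_Q|f|+\ell\sup_x[f(\cdot,x)]_{C^{1/2}_t}\Big)\langle w\rangle_Q.\tag{2.2}$$

The next lemma is the usual dyadic sewing argument; compare [Gub04, Züs11].

**Lemma 2.1.** *Let $\vartheta\in(0,1)$ and let $H(z,y)$ be continuous. Suppose that*
$$|\operatorname{av}_{Q'}(H(\cdot,y)-H(\cdot,y'))|\le\Lambda\ell_{Q'}^{\vartheta-1}|y-y'|$$
*for all cubes $Q'\subset Q$ and all $y,y'\in w(Q)$. Then, for $z\in Q$,*
$$|\operatorname{av}_Q(H(\cdot,w)-H(\cdot,w(z)))|\lesssim\Lambda\ell_Q^{\vartheta-1}\langle w\rangle_Q.$$
*In particular, $|fw|_Q\lesssim|f|_Q\|w\|_Q$.*

*Proof.* Divide $Q$ into cubes of size $2^{-k}\ell$ and freeze $w$ at a point of each. Passing from $k$ to $k+1$ changes the average by $O(\Lambda(2^{-k}\ell)^{\vartheta-1}2^{-k}\langle w\rangle_Q)$. Sum over $k$. ∎

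### 2.2 Weighted spaces

Fix a scale $L\le1$ and work on $[0,L^2]\times\mathbb R^d$. A cube in this set is *admissible* if its initial time is at least $\ell_Q^2$. With suprema over admissible cubes, define
$$[w]_{\mathcal X}=L^\varepsilon[w]_\varepsilon+\sup_Q(L/\ell_Q)^\varepsilon\langle w\rangle_Q,\qquad\|w\|_{\mathcal X}=\|w\|_\infty+[w]_{\mathcal X},$$
$$|f|_{\mathcal Y}=\sup_Q(L/\ell_Q)^\varepsilon|f|_Q,\qquad[\![f]\!]_\vartheta=\sup_Q\ell_Q^{1-\vartheta}|\operatorname{av}_Qf|.$$
For initial conditions we use $\|\phi\|_{\varepsilon,L}=\|\phi\|_\infty+L^\varepsilon[\phi]_\varepsilon$. Finiteness of $\|v\|_{\mathcal X}$ is condition 1 of Definition 1.4. Note that $|f|_Q\le\ell_Q^{1+\varepsilon}[\![f]\!]_\varepsilon$. Restriction to any time interval of length $L'^2$ reduces $[w]_{\mathcal X}$ by at least the factor $(L'/L)^\varepsilon$.

Given $x_0$, an admissible cube is *$x_0$-admissible* if its spatial distance to $x_0+\mathbb Z^d$ is at least $\ell_Q$. Using only these cubes, and replacing $\varepsilon$ by $\eta$ in $L^\varepsilon[w]_\varepsilon$ and in the weights $(L/\ell_Q)^\varepsilon$, gives spaces $\mathcal X'$ and $\mathcal Y'$. They will measure the response to a perturbation of the noise near $x_0$.

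The space $\mathcal X'$ is an algebra. For $H=H(x,y)$ and $[v]_{\mathcal X}\le1$, the chain rule gives
$$\|H(\cdot,v)\|_{\mathcal X'}\lesssim\sup_y\max_{j\le3}\|\partial_y^jH(\cdot,y)\|_{\mathcal X'}.\tag{2.3}$$

Both $\{t=0\}$ and $\{x=x_0\}$ have parabolic codimension at least $2$, because $d\ge2$. This gives the following Whitney property.

**(W)** When a dyadic cube of size $\ell$ is decomposed into maximal admissible, or $x_0$-admissible, dyadic cubes, those of size $\ell'$ fill a fraction $O((\ell'/\ell)^2)$.

Applying Lemma 2.1 on these cubes and summing $(\ell'/\ell)^2\ell'^{\,\varepsilon-1}$, we obtain, for continuous $f$,
$$[\![fw]\!]_\varepsilon\lesssim[\![f]\!]_\varepsilon\|w\|_{\mathcal X'}.\tag{2.4}$$

The following Schauder estimates are proved in the Appendix.

**Lemma 2.2.** *For $w\in\mathcal X$,*
$$[w]_{\mathcal X}\lesssim L^\varepsilon[w(0)]_\varepsilon+|\mathcal Hw|_{\mathcal Y},\qquad[w]_{\mathcal X'}\lesssim L^\eta[w(0)]_\eta+|\mathcal Hw|_{\mathcal Y'}.$$
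*The same holds, uniformly in $\tau\le L^2$, when all norms are restricted to $[0,\tau]$. If $w$ is smooth and independent of time, then $\|w\|_{\mathcal X'}\lesssim\|w\|_\infty+|\Delta w|_{\mathcal Y'}$.*

## 3 Properties of the driftless stationary equation

Fix an irrational $\beta<\gamma$ larger than $\gamma/2$ and $1-d/4$, and larger than $1/2$ if $\gamma>1/2$. Let $\zeta$ be the projection of $\xi$ onto the Fourier modes $|k|>K$.

**Proposition 3.1.** *For $K$ large there are counterterms $C_\delta$ and random variables $\mathcal G_\delta(\zeta)\ge0$ with the following properties.*

*(i) The $\mathcal G_\delta$ lie in a fixed finite sum of Wiener chaoses and converge in $L^2$ to some $\mathcal G$ with $\mathbb P(\mathcal G<1)>0$.*

*(ii) On $\{\mathcal G_\delta<3\}$, (1.4) has a smooth solution that depends continuously on $\zeta_\delta$. The functions $\Phi-y$, $\Theta-\mathbb I$ and all their $y$-derivatives are bounded in $\mathcal C^\beta$, and $J$ and its $y$-derivatives are bounded in $\mathcal C^{\beta-1}$. The bounds are deterministic and uniform in $y$ and $\delta$. Moreover, $\Psi-\mathbb I$, $\Theta-\mathbb I$, $P-\mathbb I$, $s_{ji}$ and $e_i$ are bounded by $1/(10d)$.*

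*(iii) On $\{\mathcal G<1\}$, the gauges converge in probability in all these norms.*

*Proof.* This is the only place where regularity structures are used. Fix $\gamma'\in(\beta,\gamma)$, put $\varsigma=K^{\gamma'-\gamma}$, and write $\zeta=\varsigma\hat\zeta$. The covariance of $\hat\zeta$ is bounded by $(1-\Delta)^{2-\gamma'-d/2}$. So $\hat\zeta$ satisfies the corresponding spectral gap inequality uniformly in $K$.

Consider the system on $\mathbb T^d$
$$\begin{aligned}(1-\Delta)\Phi&=y+\varsigma\sigma(\Phi)\hat\zeta,&(1-\Delta)\Psi&=\mathbb I+\varsigma(\nabla\sigma(\Phi)\Psi)\hat\zeta,\\(1-\Delta)N_i&=2P\Psi^{-1}\partial_i\Psi,&(1-\Delta)N_0&=P+\Psi-P\Psi^{-1},\end{aligned}\tag{3.1}$$
where $P=N_0-\partial_iN_i$ and matrix inversion is extended smoothly outside a neighbourhood of $\mathbb I$. Give the noise degree $\beta-2$. The system is subcritical, with $\Phi,\Psi,P$ of regularity $\beta$ and $N_i$ of regularity $1+\beta$. We use its regularity structure [BHZ19], built with an even kernel, and three results.

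* **(a)** If every tree with at least two noises has degree above $-d/2$, then the BPHZ models of the mollified noise converge. Their moments are bounded in terms of the spectral gap constant [HS24]; see also [CH16]. Here these degrees are at least $2\beta-2>-d/2$.
* **(b)** Reconstruction, multiplication, smooth composition and integration of modelled distributions are locally Lipschitz, jointly with the model [Hai14, Sections 3–5].
* **(c)** For the BPHZ model of a smooth noise, the reconstruction of an abstract solution solves the system with counterterms. These are sums, over the trees of negative degree on each right-hand side, of the BPHZ constant times the normalised elementary differential [BCCH21]. This identity is local and algebraic, and does not use a time variable.

*The variables $\mathcal G_\delta$.* Let $\Pi^\delta$ be the model of $\hat\zeta_\delta$, and let $\varphi^n_x$ be the $L^1$-normalised wavelet scaling functions. Set
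$$\mathcal G_\delta=c\sum_{|\tau|<0}\sum_{n\ge0}\sum_{x\in2^{-n}\mathbb Z^d/\mathbb Z^d}\big(2^{n|\tau|}\Pi^\delta_x\tau(\varphi_x^n)\big)^p.$$
Apply (a) with a slightly larger $\beta$. For large even $p$ the series converges, and for small $c$ we have $\mathbb E\mathcal G_\delta\le1/2$ uniformly in $K$ and $\delta$. This and (a) give (i). As in the proof of [Hai14, Theorem 10.7], the norm of the model is bounded by a function of $\mathcal G_\delta$.

*The fixed point.* Work on $\{\mathcal G_\delta<3\}$, with modelled distributions of some order in $(2-\beta,2)$. For small $\varsigma$ the first equation in (3.1) is a contraction near the constant $y$, uniformly in $y$. Its $y$-derivatives solve linear equations with the same contracting part, and the first derivative solves the second equation. Hence $\Phi-y$ and $\Psi-\mathbb I$ are $O(\varsigma)$.

The last two equations form an affine fixed point problem for $P$ whose linear part is $O(\varsigma)$. So $P-\mathbb I=O(\varsigma)$. Put $\Theta=P\Psi^{-1}$, and let $J_i$ be the reconstruction of $2P\Psi^{-1}\partial_i\Psi-\partial_iP$. This takes values in a sector of regularity $\beta-1$ and is $O(\varsigma)$. The bounds, the continuity and the convergence now follow from (a) and (b).

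*The equations.* A tree with $k$ noises has degree $k\beta+\iota$ for an integer $\iota$. The parity of $\iota$ is that of the total number of derivatives and polynomial decorations. Since the kernel and the law of the noise are invariant under $x\mapsto-x$, the BPHZ constant vanishes when $\iota$ is odd.

In the equation for $N_i$ all trees have $\iota\ge-1$, and in that for $N_0$ they have $\iota\ge0$. So neither has a counterterm. In the equation for $\Phi$ we have $\iota\ge-2$, with equality only for trees without polynomial decorations. Its counterterm is therefore a function $-C_\delta(\Phi)$ of the form described after Theorem 1.5. This proves the first equation in (1.4).

The equations for $N_i$ and $N_0$ now give $J_i=\Theta\,\partial_i\Psi-\partial_i\Theta\,\Psi$ and $\Theta\Delta\Psi-\Delta\Theta\,\Psi=\Psi-\Theta$. Substituting $\Delta\Psi=\Psi-\mathbb I-\partial_uG\,\Psi$ and cancelling $\Psi$ gives the second equation in (1.4). Smoothness follows by elliptic regularity. ∎

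*Reduction to $\{\mathcal G<1\}$.* Let $p$ range over the trigonometric polynomials with rational coefficients and frequencies above $K$. The union of the events $\{\mathcal G(\zeta-p)<1\}$ has positive probability and is invariant under translation by each such $p$. By the Gaussian zero–one law [Bog98, Section 2.5], it has probability one. Taking the first admissible $p$ in a fixed enumeration, we use $\xi=(\zeta-p)+(\xi-\zeta+p)$ as the decomposition in Section 1.2. The counterterm does not depend on $p$.

For each $p$, the Cameron–Martin theorem gives an equivalent measure under which $\zeta-p$ has the law of $\zeta$. This preserves null sets and convergence in probability. It thus suffices to prove Theorem 1.5 on $\{\mathcal G<1\}$ for the noise $\zeta+g$, where $g$ is independent of $\zeta$. By conditioning, we may assume a deterministic bound on $\|g\|_{C^1}$.

From now on, $\delta\to0$ means along a sequence on which the convergences in Proposition 3.1 are almost sure.

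## 4 The transformed equation

This section is deterministic. The gauge is one from Proposition 3.1(ii), or a limit of such gauges.

**Lemma 4.1.** *Suppose $\langle v\rangle_Q\le1$, and let $P_Q$ be the value of $P(\cdot,v)$ at a point of $Q$. Then*
$$|\mathcal E(v)-P_Q\mathcal Hv|_Q\lesssim(\ell^\varepsilon+\langle v\rangle_Q)\langle v\rangle_Q+\ell^2,\tag{4.1}$$
$$|D\mathcal E(v)w-P_Q\mathcal Hw|_Q\lesssim(\ell^\varepsilon+\langle v\rangle_Q)\|w\|_Q.\tag{4.2}$$
*If $[v]_{\mathcal X}\le1$, then every $D^j\mathcal E(v)$, $j\ge1$, is a bounded multilinear map from $\mathcal X'$ to $\mathcal Y'$.*

*Proof.* Freeze the coefficients $P$ and $a$ at the chosen point. The frozen principal part is $P_Q\mathcal H$, because $s_{ji}$ is antisymmetric. The oscillation and rescaled Hölder seminorm of each coefficient are $O(\ell^\varepsilon+\langle v\rangle_Q)$. Its rescaled $C^{1/2}$ seminorm in time is $O(\langle v\rangle_Q)$, since the gauge is independent of time. Now (4.1) and (4.2) follow from (2.2), as $q$ is at most quadratic in the gradient.

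In the same way, every term of $|D^j\mathcal E(v)(w_1,\dots,w_j)|_Q$ is bounded by $(\ell+\langle v\rangle_Q)\prod_i\|w_i\|_Q$ or by some $\langle w_k\rangle_Q\prod_{i\ne k}\|w_i\|_Q$. Both carry the required factor $(\ell/L)^\eta$. ∎

**Lemma 4.2.** *There are $c_2>0$ and $C_1\ge1$ with the following property. If $w\in\mathcal X$ and*
$$|\mathcal Hw|_Q\le(\ell_Q/L)^\varepsilon(\Lambda+c_2\|w\|_Q)$$
*for all admissible $Q$, then $\|w\|_{\mathcal X}\le C_1(\|w(0)\|_{\varepsilon,L}+\Lambda)$. The analogous statement holds in $\mathcal X'$ with exponent $\eta$.*

*If $\Lambda=0$, the estimate in $\mathcal X$ also holds for $w/\varpi((\cdot-x_*)/L)$, where $x_*$ is arbitrary and $\varpi(x)=\exp(c_2\sqrt{1+|x|^2})$.*

*Proof.* Use Lemma 2.2 together with $\|w\|_\infty\le\|w(0)\|_\infty+[w]_{\mathcal X}$, and absorb the term containing $c_2$. On $Q$, the weight divided by one of its values differs from $1$ by $O(c_2\ell/L)$ in $\|\cdot\|_Q$. So the weighted function satisfies the hypothesis with $O(c_2)$ in place of $c_2$, and this can also be absorbed. ∎

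Fix $c_1\le1/8$ much smaller than $c_2$, and then $c_0$ much smaller than $c_1$. We call $v$ *flat* if $[v]_{\mathcal X}\le c_1$, and we set
$$\mathcal D(L)=\{\phi\in\mathcal C^{\varepsilon+}:L^\varepsilon[\phi]_\varepsilon\le c_0\}.$$
A flat $v$ is *$R$-regular* for $F$ if
$$[\![\partial_y^jF(\cdot,v+y)]\!]_\varepsilon\le R\qquad\text{for }|y|\le1,\ j=0,1.$$

**Lemma 4.3.** *Let $F=F[f]$ with $f\in\mathcal C^\infty$. For every $R$ there is $\bar L(R)>0$, independent of $f$, such that the following hold for $L\le\bar L(R)$.*

*(i) Let $\delta>0$, and let $v$ be a classical solution of (1.5) with $v(0)\in\mathcal C^{\varepsilon+}$ and $L^\varepsilon[v(0)]_\varepsilon\le2c_0$. Suppose that $[\![F(\cdot,v)]\!]_\varepsilon\le R$ on every $[0,\tau]$ on which $v$ is flat. Then $v$ is flat.*

*(ii) Let $v$ be $R$-regular and let $\tilde v$ be a flat solution of (1.5). Suppose that either $\|\tilde v-v\|_\infty\le1$ or $\tilde v$ is also $R$-regular. Then, with a constant independent of $R$,*
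$$\|\tilde v-v\|_{\mathcal X}\lesssim\|\tilde v(0)-v(0)\|_{\varepsilon,L}+L[\![\mathcal E(v)-F(\cdot,v)]\!]_\varepsilon.$$
*If the last term vanishes, the estimate also holds with the weight of Lemma 4.2.*

*(iii) Suppose that some $v$ is $R$-regular for the limiting $F$. Let $\phi^\delta\to\phi\in\mathcal D(L)$ in $\mathcal C^{\varepsilon+}$, with $\|\phi-v(0)\|_\infty\le1/4$. Then the limiting equation (1.5) has a unique solution in $\mathcal X$ starting from $\phi$, and it is flat. The classical solutions starting from $\phi^\delta$ converge to it uniformly, and in $C^1$ at each positive time.*

*Proof.* (i) Let $m(\tau)$ be the seminorm $[v]_{\mathcal X}$ on $[0,\tau]$. It is continuous and $m(0+)\le2c_0$, since $v$ is a limit in $\mathcal X$ of smooth functions. While $m\le c_1$, Lemma 2.2 and (4.1) give
$$m\le C\big(c_0+(L^\varepsilon+c_1)m+(1+R)L\big)\le c_1/2.$$
So $m$ never reaches $c_1$.

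(ii) Put $w=\tilde v-v$. On every admissible cube,
$$|F(\cdot,\tilde v)-F(\cdot,v)|_Q\lesssim R\ell^{1+\varepsilon}\|w\|_Q.\tag{4.3}$$
If $\sup_Q|w|\le1$, this is Lemma 2.1 with $H(\cdot,y)=F(\cdot,v+y)-F(\cdot,v)$. Otherwise $\tilde v$ is regular, and we bound the two terms separately. Now write $\mathcal E(\tilde v)-\mathcal E(v)=\int_0^1D\mathcal E(v+sw)w\,ds$ and apply (4.2). The average of the matrices $P_Q$ has an inverse of norm at most $2$. So Lemma 4.2 applies.

(iii) For small $\delta$, $v$ is $(R+1)$-regular for the approximate gauge. While the classical solution is flat, it stays within distance $1$ of $v$. Lemma 2.1 then verifies the hypothesis of (i), with a multiple of $R+1$. So the classical solutions are flat. They have uniformly convergent subsequences. By (2.2), used with a smaller exponent, every limit solves the limiting equation.

For uniqueness, take two solutions in $\mathcal X$ that agree at some time. On a short interval after that time both are flat, and both are regular because $f$ is smooth. By (ii) they agree on that interval, and hence everywhere. ∎

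## 5 Averaging along all solutions

In Sections 5–7 we assume that $b$ is supported in a fixed ball, and $f\in\mathcal C^\alpha$ denotes another distribution supported in that ball. All scales $L$ are powers of $2$. For $n\ge0$ put
$$\lambda=2^n,\qquad n'=\lceil(1-\kappa)n\rceil-1,\qquad\bar r=\lambda^{-(1-\kappa)/\gamma}.$$

Fix $R$ and $L_*$. Let $E\subset\{\mathcal G<1\}$ be an event on which the following holds. For every $L\le L_*$ and $\phi\in\mathcal D(L)$, equation (1.5) with drift $b_{\le n'}$ has a flat solution $v_{n'}[\phi]$ starting from $\phi$, and
$$\sup_{|y|\le1}[\![\partial_y^jF[b_{\le n'}](\cdot,v_{n'}[\phi]+y)]\!]_{2\varepsilon}\le R\,2^{n'(j-1)_+},\qquad0\le j\le j_0.\tag{5.1}$$
On $E$ define
$$N_{n,j}(f)=\sup_{L\le L_*}\ \sup_{\phi\in\mathcal D(L)}\ \sup_{|y|\le3}\ [\![\partial_y^jF[f_n](\cdot,v_{n'}[\phi]+y)]\!]_{2\varepsilon}.$$
By Lemma 4.3(ii), the suprema may be taken over countable sets.

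**Theorem 5.1.** *If $L_*$ is small enough in terms of $R$, then for every $j\ge0$,*
$$\mathbb E\big[\mathbf 1_EN_{n,j}(f)\big]\lesssim\|f\|_{\mathcal C^\alpha}2^{n(j-1-2\nu)}.$$
*The constant and the required smallness of $L_*$ do not depend on $n$, and the constant does not depend on $L_*$.*

The proof follows two preparatory lemmas. We first construct the reference solutions. Fix a power of two $A\ge4$ with
$$A^\varepsilon\ge2c_1/c_0,\qquad A^\mu\ge(2C_1)^\kappa,$$
and set $D=(1+1/\gamma)/\kappa$ and $I=\lfloor\kappa\log_A\lambda\rfloor$. Then
$$(2C_1)^I\le\lambda^\mu,\qquad A^{-DI}\lesssim\bar r/\lambda.\tag{5.2}$$

Let $C_2$ be a large multiple of the constant in Lemma 4.3(ii). The set
$$\mathcal K=\{\psi\in C^1(\mathbb R^d;\mathbb R^m):|\psi|+|\nabla\psi|\le C_2\varpi(\cdot/2)\}$$
is totally bounded for the norm $\|\psi/\varpi\|_{\varepsilon,1}$, since $\varpi(x/2)/\varpi(x)\to0$ at infinity. Choose a finite $\frac12A^{-D}$-net $\mathsf N\subset C_c^\infty$ for it. Next choose $\vartheta>0$ with $\vartheta[\psi]_\varepsilon\le c_0/4$ for all $\psi\in\mathsf N$, and finally a large integer $i_0$. None of $A,\mathsf N,\vartheta,i_0$ depends on $n$.

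A *label* consists of a scale $L_0\le A^{-i_0}L_*$, a point $x_*$, a point $y_0\in A^{-i_0}\mathbb Z^m$, and $\psi_0,\dots,\psi_{I-1}\in\mathsf N$. Its *chain* is defined as follows. Put $L_i=A^{-i}L_0$ and $\phi_0=y_0$. Let $v^{(i)}=v_{n'}[\phi_i]$ on $[0,L_i^2]$, and set
$$\phi_{i+1}=v^{(i)}(L_i^2-L_{i+1}^2)+\vartheta A^{-Di}\sum_{k\in\mathbb Z^d}\psi_i\Big(\frac{\cdot-x_*-k}{L_{i+1}}\Big).\tag{5.3}$$
For large $i_0$ the summands have disjoint supports. If $v^{(i)}$ is flat, then
$$L_{i+1}^\varepsilon[\phi_{i+1}]_\varepsilon\le A^{-\varepsilon}c_1+c_0/2\le c_0.\tag{5.4}$$
So on $E$ every chain is well defined. Its *final cube* is the admissible cube
$$Q_*=[\tfrac34L_I^2,L_I^2]\times(x_*+[0,L_I/2]^d).$$

**Lemma 5.2.** *On $E$, let $v=v_{n'}[\phi]$, let $Q$ be an admissible dyadic cube, and put $L_0=A^{-i_0}\ell_Q$. Let $Q'\subset Q$ be a dyadic cube of size $L_I/2$ with spatial corner $x_*$. Then there is a label with these $L_0$ and $x_*$, and with $|y_0-v|\le1$ on $Q$, such that*
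$$\sup_{Q'}|v-v^{(I)}|\lesssim\bar r/\lambda.$$
*Here $Q_*$ is identified with $Q'$ by a time translation.*

*Proof.* Let $t_*$ be the final time of $Q'$, and put $s_i=t_*-L_i^2>0$ and $\varpi_i=\varpi((\cdot-x_*)/L_i)$. Then $v(s_i)\in\mathcal D(L_i)$. The equation is autonomous, so $v(s_i+\cdot)=v_{n'}[v(s_i)]$, which is $R$-regular by (5.1). We choose the label so that
$$\|(v(s_i)-\phi_i)/\varpi_i\|_{\varepsilon,L_i}\le\vartheta A^{-Di}.\tag{5.5}$$

Let $y_0$ be a lattice point nearest to $v(s_0,x_*)$. By flatness, the left side of (5.5) for $i=0$ is $O(A^{-i_0\varepsilon})$, which is at most $\vartheta$.

Suppose that (5.5) holds for $i$, and put $w=v(s_i+\cdot)-v^{(i)}$. The weighted estimate in Lemma 4.3(ii) gives $\|w/\varpi_i\|_{\mathcal X}\lesssim\vartheta A^{-Di}$. At time $L_i^2-L_{i+1}^2\ge\frac34L_i^2$, it follows that
$$|w|+L_i|\nabla w|\le C_2\vartheta A^{-Di}\varpi_i.$$
At that time, therefore, $\vartheta^{-1}A^{Di}w(x_*+L_{i+1}\cdot)$ belongs to $\mathcal K$. Let $\psi_i$ be a nearest point of $\mathsf N$. For large $i_0$, the terms with $k\ne0$ in (5.3) have weighted norm at most $\frac12\vartheta A^{-D(i+1)}$. This proves (5.5) for $i+1$.

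One more application of the weighted estimate, at $i=I$, and (5.2) finish the proof. ∎

Normalise $\|f\|_{\mathcal C^\alpha}=1$, and let $\mathsf f$ be a scalar component of $\lambda^{\alpha-j}\partial_y^jF[f_n]$. Then $|\mathsf f|\lesssim1$ and $|\partial_y\mathsf f|\lesssim\lambda$. The next lemma is proved in Section 6.

**Lemma 5.3.** *For every label with $L_I\ge\bar r$, every $y$, and every even $p$,*
$$\mathbb E\big[\mathbf 1_E\big(\operatorname{av}_{Q_*}\mathsf f(\cdot,v^{(I)}+y)\big)^p\big]\lesssim(\bar r/L_I)^p.$$

*Proof of Theorem 5.1.* The derivatives of $f_n$ are $O(\lambda^{-k})$, for every $k$, at distance at least $1$ from the support of $f$. So if $|v|$ exceeds a suitable constant somewhere on $Q$, then $|\mathsf f(\cdot,v+y)|\lesssim\bar r$ on $Q$. In the remaining cases, the point $y_0$ of Lemma 5.2 lies in a fixed finite set.

Consider the labels with such $y_0$, with $L_I\ge\bar r$, and with $x_*\in(L_I/2)\mathbb Z^d$ modulo $\mathbb Z^d$. Let $y$ range over a grid of mesh $\bar r/\lambda$ in $\{|y|\le3\}$. Since $|\mathsf N|^I$ is at most a fixed power of $\lambda$, there are $O(\lambda^C)$ pairs of a label and a grid point. Let $Z$ be the maximum over these pairs of
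$$(L_I/\bar r)\,\big|\operatorname{av}_{Q_*}\mathsf f(\cdot,v^{(I)}+y)\big|.$$
Lemma 5.3 with $p\ge C/\kappa$ gives $\mathbb E[\mathbf 1_EZ]\lesssim\lambda^\kappa$.

Now take any $v=v_{n'}[\phi]$, any $|y|\le3$, and any admissible dyadic cube $Q$. The subcubes in Lemma 5.2 have size comparable to $\lambda^{-\kappa}\ell_Q$. If $L_I\ge\bar r$, we apply that lemma to each of them, and otherwise we use $|\mathsf f|\lesssim1$. This gives
$$|\operatorname{av}_Q\mathsf f(\cdot,v+y)|\lesssim\min\big(1,(1+Z)\lambda^\kappa\bar r/\ell_Q\big).$$
Hence $[\![\mathsf f(\cdot,v+y)]\!]_{2\varepsilon}\lesssim(1+Z)\lambda^\kappa\bar r^{1-2\varepsilon}$. Finally, by (2.1),
$$\lambda^{2\kappa}\bar r^{1-2\varepsilon}\le\lambda^{-(1-3\varepsilon)/\gamma}\le\lambda^{\alpha-1-2\nu}.\qquad∎$$

## 6 Integration by parts in localised directions

We now prove Lemma 5.3. It is trivial for bounded $n$, so let $n$ be large. Fix the label, write $F=F[b_{\le n'}]$, and set
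$$M=\lambda^{1-\kappa/2},\qquad r^\gamma=\lambda^{\mu-1},\qquad\rho=r^{\gamma-\eta}.$$
By (2.1),
$$\rho\le\lambda^{2\mu-1},\qquad r/\bar r\le\lambda^{-\kappa/2},\qquad r^\gamma(r/\bar r)^{\varepsilon/2}+r^{\gamma+\varepsilon/4}\le2\lambda^{-1-\mu}.\tag{6.1}$$
We work with $0<\delta\le r$. On $\{\mathcal G_\delta<3\}$ the chain is then defined by classical solutions and is smooth.

### 6.1 A smooth cutoff

For a large even integer $p_0$, define
$$\mathcal T=\sum_{i\le I}\ \sum_{j\le j_0}\ \sum_Q\Big(M^{-(j-1)_+}\ell_Q^{1-\varepsilon}\operatorname{av}_Q\partial_y^jF(\cdot,v^{(i)})\Big)^{p_0}.$$
We sum over scalar components and over admissible dyadic cubes $Q\subset[0,L_i^2]\times\mathbb T^d$ with $\ell_Q\ge\lambda^{-2|\alpha|-4}$. There are $O(\lambda^{C_3})$ terms, for some $C_3=C_3(d,\alpha)$. Choose $p_0>\max((d+2)/\varepsilon,4C_3/\kappa)$.

On $E$, Lemma 4.3(iii), applied successively, shows that the approximate chain converges uniformly to the limiting one. By (5.1), the limit of $\mathcal T$ is at most a constant times $\sum_i\sum_Q(R\ell_Q^\varepsilon)^{p_0}$. It is therefore at most $R_1/2$, for a constant $R_1=R_1(R)$.

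Let $\chi_0\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\chi=\chi_0(\mathcal G_\delta)\,\chi_0(\mathcal T/R_1).$$
Then $\chi=1$ on $E$ for all small $\delta$. By Fatou's lemma, it suffices to prove Lemma 5.3 for $\delta>0$, with $\chi$ in place of $\mathbf 1_E$.

On $\{\mathcal G_\delta<3,\ \mathcal T<3R_1\}$ we have
$$[\![\partial_y^jF(\cdot,v^{(i)})]\!]_\varepsilon\lesssim M^{(j-1)_+}\qquad\text{for all }j\ge0.\tag{6.2}$$
Indeed, the small cubes and the orders $j>j_0$ omitted from $\mathcal T$ are covered by the bound $|\partial_y^jF|\lesssim\lambda^{(1-\kappa)j+|\alpha|+1}$. We take $L_*$ small in terms of the constants in (6.2) for $j=0,1$. Then Lemma 4.3(i) and (5.4) show that every $v^{(i)}$ is flat on this event.

### 6.2 Derivatives of the gauge

Fix $x_0$, and a smooth compactly supported function $\bar h$ equal to $1$ on the unit ball. Let $h^0$ be the projection of $r^\gamma\bar h((\cdot-x_0)/r)$ onto the frequencies above $K$. We perturb the noise to
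$$\zeta^\theta=\zeta-\theta\Delta h^0,\qquad\theta\in\mathbb R^{m_0}.$$
The Cameron–Martin norm of $\Delta h^0$ is at most $\|h^0\|_{H^{\gamma+d/2}}\lesssim1$.

The mollified noise changes by $\theta k$, where $k=-\Delta h$ and $h=\varrho_\delta*h^0$. The projection removes only a function of size $O(r^{\gamma+d})$ in each $C^j$. With distance measured on the torus, we thus have
$$h(x_0)=r^\gamma(1+O(r)),\qquad|\nabla^jh(x)|\lesssim r^{\gamma+1}(r+|x-x_0|)^{-1-j}.\tag{6.3}$$
Consequently,
$$\|h\|_{\mathcal X'}\lesssim\rho,\qquad|Hk|_{\mathcal Y'}\lesssim\rho\|H\|_\infty.\tag{6.4}$$

Below, $\partial_\theta^l$ denotes the derivatives of order $l$ at $\theta=0$. Put $B=\Psi^{-1}\sigma(\Phi)=P^{-1}F[\sigma]$. The next lemma identifies the leading response to the perturbation.

**Lemma 6.1.** *Let $[v]_{\mathcal X}\le1$. Let $\mathcal L$ be a linear operator with $|\mathcal Lw-P_Q\mathcal Hw|_Q\lesssim(\ell_Q/L)^\varepsilon\|w\|_Q$ on admissible cubes. Then*
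$$\big|\mathcal L\big(B(x_0,v)h\big)-F[\sigma](\cdot,v)k\big|_{\mathcal Y'}\lesssim r^\gamma(r/L)^{\varepsilon-\eta}.$$

*Proof.* Let $Q$ be $x_0$-admissible, at distance $\mathsf d\ge\ell$ from $x_0$. By (6.3), $\|h\|_Q\lesssim r^{\gamma+1}/(r+\mathsf d)$. Replacing $\mathcal L$ by $P_Q\mathcal H$, and $B(x_0,v)$ by one of its values $B_Q$, costs $O((\ell/L)^\varepsilon\|h\|_Q)$.

What remains is $(P_QB_Q-F[\sigma](\cdot,v))k$. By (2.2), its norm on $Q$ is at most a constant times
$$\big(\mathsf d^\varepsilon+(\ell/L)^\varepsilon\big)\frac{\ell^2r^{\gamma+1}}{(r+\mathsf d)^3}\lesssim(\ell/L)^\varepsilon\frac{r^{\gamma+1}}{r+\mathsf d}.$$
Multiply by $(L/\ell)^\eta$ and use $\ell^{\varepsilon-\eta}r/(r+\mathsf d)\le r^{\varepsilon-\eta}$. ∎

We express the perturbed gauge through the unperturbed one, defining $V^\theta$ and $Y^\theta$ by
$$\Phi^\theta(x,y)=\Phi(x,V^\theta(x,y)),\qquad\Theta^\theta(x,y)=Y^\theta(x,y)\,\Theta(x,V^\theta(x,y)).\tag{6.5}$$
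Thus $V^0=y$ and $Y^0=\mathbb I$.

**Lemma 6.2.** *On $\{\mathcal G_\delta<3\}$, the gauge is smooth in $\theta$ near $0$. Uniformly in $y$ and $L\le1$,*
$$\|\partial_\theta^l\partial_y^j(V,Y)\|_{\mathcal X'}\lesssim\rho^l\qquad(l\ge1,\ j\ge0),\tag{6.6}$$
$$\big\|\partial_y^j\big(\partial_\theta V-B(x_0,y)h\big)\big\|_{\mathcal X'}\lesssim\lambda^{-1-\mu}\qquad(j\le3).\tag{6.7}$$

*Proof.* It suffices to take $L=1$. For any smooth $V$ and $u=\Phi(x,V)$, the computation of Section 1.2 gives
$$\Theta(x,V)\big[(1-\Delta)(u-y)-G(x,u)-\sigma(u)\theta k\big]=\mathcal M(V)-F[\sigma](x,V)\theta k,$$
where
$$\mathcal M(V)=-\partial_j(a_{ji}\partial_iV)-q(x,V,\nabla V)+\Theta(x,V)(V-y).$$
Both sides vanish at $V=V^\theta$. Differentiate the identity there in a direction $w$, multiply by $Y^\theta$, and integrate over $\mathbb T^d$. By the second equation in (1.4), the left side becomes $\int\Psi(x,V^\theta)w$. Hence $(V^\theta,Y^\theta)$ solves
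$$\mathcal M(V)=F[\sigma](x,V)\theta k,\qquad D\mathcal M(V)^*Y-\Psi(x,V)=Y\partial_yF[\sigma](x,V)\theta k.\tag{6.8}$$

Each term on the left of (6.8) is either the divergence of an expression affine in $(\nabla V,\nabla Y)$, or a polynomial of degree at most two in these gradients. The proof of Lemma 4.1 therefore shows that all derivatives in $(V,Y,y)$ at $(y,\mathbb I,y)$ are bounded from $\mathcal X'$ to $\mathcal Y'$.

The linearisation in $(V,Y)$ is triangular. Its diagonal entries are
$$\mathcal L_0w=-\partial_j(a_{ji}\partial_iw)-e_i\partial_iw+\Theta w$$
and $\mathcal L_0^*$, with coefficients evaluated at $(x,y)$. By the smallness in Proposition 3.1(ii), both are coercive on $H^1$. The implicit function theorem and the continuity of the gauge now give smoothness in $\theta$.

We claim that, for $\mathcal L_0$ and likewise for $\mathcal L_0^*$,
$$\|w\|_{\mathcal X'}\lesssim|\mathcal L_0w|_{\mathcal Y'}.\tag{6.9}$$
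Freezing the coefficients gives $|\Delta w|_Q\lesssim|\mathcal L_0w|_Q+\ell^\varepsilon\|w\|_Q$. The last estimate of Lemma 2.2, at a small fixed scale, yields $\|w\|_{\mathcal X'}\lesssim\|w\|_\infty+|\mathcal L_0w|_{\mathcal Y'}$. By interpolation with $\mathcal C^\eta$, we may replace $\|w\|_\infty$ by $\|w\|_{L^2}$. Coercivity, (W) and Lemma 2.1 give
$$\|w\|_{L^2}^2\lesssim\int w\cdot\mathcal L_0w\lesssim\|w\|_{\mathcal X'}|\mathcal L_0w|_{\mathcal Y'}.$$
This proves (6.9).

Differentiating (6.8) and using (6.4) and (6.9) proves (6.6), by induction on $l$ and then on $j$. Next, $\mathcal L_0\partial_\theta V=F[\sigma](x,y)k$. By Lemma 6.1 with $v=y$, the left side of (6.7) for $j=0$ is $O(r^\varepsilon\rho)$. For every $j$ it is $O(\rho)$. Interpolating in $y$ between the orders $0$ and $6$ gives $O(r^{\varepsilon/2}\rho)$ for $j\le3$. Since $\eta\le\varepsilon/4$, (6.7) follows from (6.1). ∎

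### 6.3 Derivatives of the chain

**Lemma 6.3.** *On $\{\mathcal G_\delta<3,\ \mathcal T<3R_1\}$, for all $l\ge1$ and $i\le I$,*
$$\|\partial_\theta^lv^{(i)}\|_{\mathcal X'}\lesssim\lambda^{-1},\qquad|\partial_\theta^l\mathcal T|\lesssim1.$$

*Proof.* Consider one stage $v=v^{(i)}$, with initial condition $\phi$ and scale $L=L_i\ge\bar r$. By (6.5), $\bar v^\theta=V^\theta(\cdot,v^\theta)$ represents the perturbed solution in the unperturbed gauge. Thus
$$\mathcal E(\bar v^\theta)=F(\cdot,\bar v^\theta)+F[\sigma](\cdot,\bar v^\theta)\theta k.\tag{6.10}$$
Let $\mathcal L=D\mathcal E(v)-\partial_yF(\cdot,v)$. By flatness, (4.2) and (6.2), it satisfies the hypothesis of Lemma 6.1, and Lemma 4.2 gives
$$\|w\|_{\mathcal X'}\le C_1\big(\|w(0)\|_{\eta,L}+2|\mathcal Lw|_{\mathcal Y'}\big).\tag{6.11}$$
The label is deterministic. So $\partial_\theta^l\phi_0=0$, and $\|\partial_\theta^l\phi_{i+1}\|_{\eta,L_{i+1}}\le\|\partial_\theta^lv^{(i)}\|_{\mathcal X'}$.

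*The first derivative.* Put $w=\partial_\theta\bar v-B(x_0,v)h$. By (6.10), Lemma 6.1 and (6.1), $|\mathcal Lw|_{\mathcal Y'}\lesssim\lambda^{-1-\mu}$. By (6.7) and (2.3), $\|w-\partial_\theta v\|_{\mathcal X'}\lesssim\lambda^{-1-\mu}$. So (6.11) gives
$$\|\partial_\theta v\|_{\mathcal X'}\le C_1\|\partial_\theta\phi\|_{\eta,L}+O(\lambda^{-1-\mu}).$$
Iterating along the chain and using (5.2) proves the bound for $l=1$.

*Higher derivatives.* Put $a_l^i=\rho^l+\|\partial_\theta^lv^{(i)}\|_{\mathcal X'}$ and $a_l^{-1}=0$. For $l\ge2$, define
$$S_l^i=\sum_{j=2}^lM^{j-1}\sum_{\substack{l_1+\dots+l_j=l\\l_1,\dots,l_j\ge1}}a_{l_1}^i\cdots a_{l_j}^i.$$
The chain rule and (6.6) give $\|\partial_\theta^l\bar v-\partial_\theta^lv\|_{\mathcal X'}\lesssim S_l^i$. Differentiating (6.10), and using Lemma 4.1, (6.2) and (6.4), gives $|\mathcal L\partial_\theta^l\bar v|_{\mathcal Y'}\lesssim S_l^i$. Therefore
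$$a_l^i\le C_1a_l^{i-1}+O(S_l^i).$$
The constant $C_1$ does not depend on $l$, and $S_l^i$ involves only lower orders. Induction on $l$ yields
$$a_l^i\lesssim M^{l-1}\big((2C_1)^i\rho\big)^l\le M^{l-1}\lambda^{l(3\mu-1)}.$$
For $l\ge2$ this is at most $\lambda^{-1}$, because $6\mu\le\kappa/2$.

*The cutoff.* By (6.5),
$$F^\theta(\cdot,v^\theta+y)=Y^\theta(\cdot,v^\theta+y)\,F(\cdot,v+y+w^\theta),\qquad w^\theta=V^\theta(\cdot,v^\theta+y)-v-y.$$
Here $w^0=0$. Every derivative of $w^\theta$ or of $Y^\theta(\cdot,v^\theta+y)$ that involves $\theta$ has norm $O(\lambda^{2\mu-1})=O(M^{-1}\lambda^{-\kappa/4})$ in $\mathcal X'$.

Apply $\partial_\theta^l\partial_y^j$ at $y=0$, and use (2.4) and (6.2). Each derivative of $F$ beyond the order $j$ costs a factor $M$ and comes with a derivative of $w^\theta$. At least one small factor occurs in every term. So the result has $[\![\cdot]\!]_\varepsilon$-norm $O(M^{(j-1)_+}\lambda^{-\kappa/4})$.

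Thus every quantity raised to the power $p_0$ in $\mathcal T$ has $\theta$-derivatives $O(\lambda^{-\kappa/4})$. By the choice of $p_0$, these derivatives are bounded in $\ell^{p_0}$. Hölder's inequality gives $|\partial_\theta^l\mathcal T|\lesssim1$. ∎

### 6.4 Proof of Lemma 5.3

Write $v=v^{(I)}$. Expanding the $p$-th power, we must average
$$\mathbb E\Big[\chi\prod_{i=1}^p\mathsf f\big(x_i,v(z_i)+y\big)\Big]\tag{6.12}$$
over $z_i=(t_i,x_i)\in Q_*$. The configurations in which every $x_i$ is within $\bar r$ of another point have relative measure $O((\bar r/L_I)^{dp/2})$. Since $d\ge2$, their contribution is acceptable. It remains to show that (6.12) is $O(\lambda^{-N})$, for every $N$, when one point is isolated. We may assume that $|x_1-x_i|\ge\bar r$ for all $i\ne1$.

Take $x_0=x_1$ and put $U_i=\Phi(x_i,v(z_i)+y)$. On the support of $\chi$, (6.5) and Lemmas 6.2 and 6.3 give
$$\partial_\theta U_i=\Psi(x_i,v(z_i)+y)\,B(x_0,v(z_i)+y)\,h(x_i)+O(\lambda^{-1}),$$
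and $\partial_\theta^lU_i=O(\lambda^{-1})$ for $l\ge2$.

For $i\ne1$, (6.3) and (6.1) give $|h(x_i)|\lesssim r^{\gamma+1}/\bar r\le\lambda^{-1}$. So all $\theta$-derivatives of $\lambda U_i$ are bounded. For $i=1$, we have instead
$$\Sigma:=r^{-\gamma}\partial_\theta U_1=\sigma(U_1)+O(\lambda^{-\mu}).$$
By Assumption 1.3, the right inverse $\Sigma^*(\Sigma\Sigma^*)^{-1}$ and all its $\theta$-derivatives are bounded.

Each factor in (6.12) is a finite sum of terms $c_i\varphi(U_i)$. Here $\varphi$ is a component of $\lambda^{\alpha-l}\nabla^lf_n$ for some $l\le j$, and $c_i$ is built from $y$-derivatives of the gauge. The $c_i$ and their $\theta$-derivatives are bounded. So it suffices to estimate $\mathbb E[\Gamma\varphi(U_1)]$, where $\Gamma$ collects $\chi$ and all the other factors.

The variable $\Gamma$ is smooth in $\theta$, and its derivatives have bounded moments of all orders. For $\chi_0(\mathcal T/R_1)$ this is Lemma 6.3. For $\chi_0(\mathcal G_\delta)$ it follows from Proposition 3.1(i) and hypercontractivity, because the direction has bounded Cameron–Martin norm.

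The function $\varphi$ is bounded and has Fourier support in an annulus of size $\lambda$. Hence $\varphi=\lambda^{-1}\sum_a\partial_a\varphi_a$, where the $\varphi_a$ have the same two properties. By the chain rule,
$$\varphi(U_1)=\frac1{\lambda r^\gamma}\sum_{a,s}\big(\Sigma^*(\Sigma\Sigma^*)^{-1}\big)_{sa}\,\partial_{\theta_s}\big[\varphi_a(U_1)\big].$$
Gaussian integration by parts states that $\mathbb E[\partial_{\theta_s}X]=\mathbb E[XZ_s]$, where $Z_s$ is a centred Gaussian variable of bounded variance whose $\theta$-derivatives are bounded constants. Since $\lambda r^\gamma=\lambda^\mu$, we obtain
$$\mathbb E[\Gamma\varphi(U_1)]=\lambda^{-\mu}\sum_a\mathbb E[\Gamma_a\varphi_a(U_1)].$$
The $\Gamma_a$ vanish off the support of $\chi$ and satisfy the same kind of bounds as $\Gamma$. Repeating the step gives any negative power of $\lambda$. ∎

## 7 Closing the induction

**Proposition 7.1.** *There is a constant $R$ and, for each small $L_*$, an event $\Omega_*\subset\{\mathcal G<1\}$ such that*
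$$\mathbb P(\{\mathcal G<1\}\setminus\Omega_*)\to0\quad\text{as }L_*\to0,$$
*and the following holds. On $\Omega_*$, for every $L\le L_*$ and $\phi\in\mathcal D(L)$, there is a flat $v[\phi]$ starting from $\phi$ that satisfies Definition 1.4. Moreover, the quantity*
$$\Lambda(f)=\sum_{n\ge0}\ \sum_{j=0,1}\ \sup_{L,\,\phi,\,|y|\le1}[\![\partial_y^jF[f_n](\cdot,v[\phi]+y)]\!]_{2\varepsilon}$$
*satisfies $\Lambda(b)\le R$ on $\Omega_*$, and $\mathbb E[\mathbf 1_{\Omega_*}\Lambda(f)]\lesssim\|f\|_{\mathcal C^\alpha}$.*

*Proof.* Put $\Omega_{-1}=\{\mathcal G<1\}$. On this event the driftless solutions $v_{-1}[\phi]$ exist by Lemma 4.3(iii), with $e^{t\Delta}\phi$ as the reference function. Define recursively
$$\Omega_n=\Omega_{n-1}\cap\{N_{n,j}(b)\le2^{n(j-1-\nu)}\text{ for }0\le j\le j_0+1\}.$$
We show by induction that on $\Omega_n$ the flat solutions $v_n=v_n[\phi]$ exist, satisfy (5.1) with $n$ in place of $n'$, and obey
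$$\|v_n-v_{n-1}\|_{\mathcal X}\le2^{-n(1+\nu)}.\tag{7.1}$$
Since $n'\le n-1$, this also shows that $\Omega_n$ is well defined.

First, Lemma 2.1 shows that whenever $\|v-v_{k'}\|_{\mathcal X}\le2^{1-k}$,
$$\sup_{|y|\le1}[\![\partial_y^jF[f_k](\cdot,v+y)]\!]_{2\varepsilon}\lesssim N_{k,j}(f)+2^{-k}N_{k,j+1}(f).\tag{7.2}$$
For $f=b$ and $j\le j_0$, the right side is $O(2^{k(j-1-\nu)})$ on $\Omega_k$. Moreover,
$$(k'+1)(1+\nu)\ge(1-\kappa)(1+\nu)k\ge k.$$
So if (7.1) holds up to an index $l\ge k'$, then (7.2) applies to $v=v_l$. Summation over $k$ determines a constant $R$, independent of $L_*$, for all the bounds below.

Suppose that the claim holds up to $n-1$, and work on $\Omega_n$. Summing (7.2) over $k\le n$ shows that $v_{n-1}$ is $R$-regular for $F[b_{\le n}]$. Lemma 4.3(iii) provides $v_n$, and Lemma 4.3(ii) gives
$$\|v_n-v_{n-1}\|_{\mathcal X}\lesssim L[\![F[b_n](\cdot,v_{n-1})]\!]_\varepsilon\lesssim L_*2^{-n(1+\nu)}.$$
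For small $L_*$ this is (7.1). Summing (7.2) with $v=v_n$ gives (5.1) and completes the induction.

Theorem 5.1 with $E=\Omega_{n-1}$ and Markov's inequality give
$$\mathbb P(\Omega_{n-1}\setminus\Omega_n)\lesssim2^{-\nu n},$$
uniformly in $L_*$. We also have the deterministic bound $N_{n,j}(b)\lesssim L_*^{1-2\varepsilon}2^{n(j-\alpha)}$. Thus, for any $n_1$, we have $\Omega_{n_1}=\Omega_{-1}$ once $L_*$ is small enough. The event $\Omega_*=\bigcap_n\Omega_n$ therefore has the stated probability.

On $\Omega_*$, let $v=v[\phi]$ be the limit of $v_n$ in $\mathcal X$. By (4.3), $F[b_{\le n}](\cdot,v)-F[b_{\le n}](\cdot,v_n)\to0$. By (4.2), $\mathcal E(v_n)\to\mathcal E(v)$. So $v$ satisfies Definition 1.4. Finally, (7.2) applies to $v$ for every $k$. The two bounds on $\Lambda$ follow by summation, using Theorem 5.1 for the second. ∎

## 8 Proof of the main result

*Proof of Theorem 1.5.* By Section 3, we may work on $\{\mathcal G<1\}$.

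*Localisation.* Let $\chi_N\in C_c^\infty(\mathbb R^m)$ equal $1$ on the ball of radius $N+1$. Then $((1-\chi_N)b)_{\le n}\to0$ uniformly on the ball of radius $N$. So a function bounded by $N$ is a solution for $b$ exactly when it is one for $\chi_Nb$. Almost surely, for every $N\in\mathbb N$, the event $\Omega_*$ for $\chi_Nb$ occurs for some $L_*$. Fix such a realisation.

Since $\beta>\varepsilon$, the map $\phi\mapsto\Phi(\cdot,\phi)$ is a bijection of $\mathcal C^{\varepsilon+}$, and it and its inverse are Lipschitz on bounded sets. We may therefore work with $v$.

*Part (i).* Every initial condition lies in $\mathcal D(L)$ for some $L$ depending only on its norm. Proposition 7.1 gives a local solution $v$. It stays within $c_1$ of its initial condition, so the cutoff has no effect for large $N$.

Let $\tilde v$ be any solution with the same initial condition. On a shorter interval it is flat and within distance $1$ of $v$. Since $\Lambda(\chi_Nb)\le R$, the estimate (4.3) holds for all the partial sums of the drift, with one constant. Passing to the limit gives
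$$|\mathcal E(\tilde v)-\mathcal E(v)|_Q\lesssim R\ell^{1+\varepsilon}\|\tilde v-v\|_Q.$$
The proof of Lemma 4.3(ii) yields $\tilde v=v$ on that interval. The argument can be restarted at any time, since Proposition 7.1 covers all initial conditions. This proves uniqueness.

The same estimate gives Lipschitz dependence on the initial condition on each short interval, and hence on $[0,T]$ for $T<T_*$. The local existence time is bounded below on bounded subsets of $\mathcal C^{\varepsilon+}$, which gives the explosion criterion.

*Part (ii).* By Proposition 7.1, $\Lambda(\chi_N(b^k-b))\to0$ in probability on each $\Omega_*$. It suffices to argue along subsequences. We may thus assume that this convergence is almost sure for all $N$ and $L_*$, and that for each $k$ the gauges converge almost surely as $\delta\to0$.

On $\{T<T_*\}$, choose $N>\sup_{[0,T]}|u|+2$. Cover $[0,T]$ by finitely many consecutive intervals of length $L^2$, with $L$ small and $L^\varepsilon[v(t)]_\varepsilon\le c_0/2$ for all $t\le T$. On each of them, $v$ is $(R+1)$-regular for $F[\chi_Nb^k]$ when $k$ is large, and
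$$[\![\mathcal E(v)-F[\chi_Nb^k](\cdot,v)]\!]_\varepsilon\le\Lambda(\chi_N(b^k-b)).$$

Apply parts (iii) and (ii) of Lemma 4.3 on these intervals in turn. For large $k$, the classical solutions with drift $\chi_Nb^k$ converge uniformly as $\delta\to0$, and their limits converge uniformly to $u$ as $k\to\infty$. In particular they are eventually bounded by $N$ on $[0,T]$, and so they coincide there with $u^{k,\delta}$. This proves (ii). ∎

## Appendix A. The Schauder estimates

*Proof of Lemma 2.2.* By scaling, take $L=1$. We treat $\mathcal X'$; the proof for $\mathcal X$ is the same. Put $\Lambda=|\mathcal Hw|_{\mathcal Y'}$, and let $f$ be $\mathcal Hw$ extended by zero outside $0<t<\tau$.

Test $f$ against an $L^1$-normalised test function at scale $\ell\le1$. Decompose $0<t<\tau$ into maximal $x_0$-admissible dyadic cubes of size at most $\ell$. Property (W) still holds, because $\{t=\tau\}$ also has codimension $2$. By Lemma 2.1, the pairing is bounded by a constant times
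$$\Lambda\sum_{\ell'\le\ell}(\ell'/\ell)^2\ell'^{\,\eta-2}\lesssim\Lambda\ell^{\eta-2},$$
where the sum is over dyadic $\ell'$. So $\|f\|_{\mathcal C^{\eta-2}}\lesssim\Lambda$. Convolution with the heat kernel gains two parabolic derivatives, and Duhamel's formula gives $[w]_\eta\lesssim[w(0)]_\eta+\Lambda$.

An $x_0$-admissible cube $Q$ is covered by a bounded number of overlapping cubes of comparable size whose backward doubles are still $x_0$-admissible. On each double, $w$ is the sum of a caloric function and the heat potential of the restriction of $f$. After rescaling, that restriction has norm $O(\ell_Q^\eta\Lambda)$ in $\mathcal C^{\varepsilon-1}$. The interior estimates give $\langle w\rangle_Q\lesssim\ell_Q^\eta([w]_\eta+\Lambda)$, as required.

For time-independent $w$, replace Duhamel's formula by the elliptic estimate $\|w\|_{\mathcal C^\eta}\lesssim\|w\|_\infty+\|\Delta w\|_{\mathcal C^{\eta-2}}$. ∎
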